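\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}
\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\CA}{\mathcal A}\nc{\CC}{\mathcal C}\nc{\CD}{\mathcal D}
\nc{\CE}{\mathcal E}\nc{\CF}{\mathcal F}\nc{\CG}{\mathcal G}
\nc{\CH}{\mathcal H}\nc{\CK}{\mathcal K}\nc{\CM}{\mathcal M}
\nc{\CN}{\mathcal N}\nc{\CO}{\mathcal O}\nc{\CR}{\mathcal R}
\nc{\CS}{\mathcal S}\nc{\CT}{\mathcal T}
\nc{\BZ}{\mathbb Z}\nc{\BV}{\mathbb V}\nc{\BS}{\mathbb S}
\nc{\Gm}{\mathbb G_m}\nc{\one}{\mathbf 1}
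\nc{\Perf}{\on{Perf}}\nc{\Sym}{\on{Sym}}\nc{\Hom}{\on{Hom}}
\nc{\End}{\on{End}}\nc{\Fun}{\on{Fun}}\nc{\Bun}{\on{Bun}}
\nc{\Hecke}{\on{Hecke}}\nc{\HH}{\on{HH}}
\nc{\CHom}{\mathcal Hom}\nc{\CEnd}{\mathcal End}
\nc{\wt}[1]{\langle #1\rangle}

\begin{document}

\title[Perfect complexes on moduli of objects]{Perfect complexes on moduli of objects and algebraic K-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety of any dimension, and let $\CM$ be the derived moduli stack of perfect complexes on $X$. We describe all perfect complexes on $\CM$ whose amplitude at a point $E$ grows at most linearly with the amplitude of $E$. Those of bounded amplitude, such as vector bundles, descend uniquely to the algebraic K-theory of $X$. All others are built from these and from tautological complexes: the category has a semiorthogonal decomposition into products of two symmetric powers of $X$, with coefficients in sheaves on K-theory. As applications, we compute the cohomology of tautological complexes, the vector fields and the Hodge cohomology of $\CM$ in terms of its global functions.
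\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed field $k$ of characteristic zero. When $X$ is a curve, a good deal is known about quasi-coherent sheaves on the stack $\Bun_G(X)$. Teleman \cite{Te} computed the cohomology of the tautological bundles. Rozenblyum \cite{Ro} proved that Hecke-equivariant sheaves are constant, and deduced that the cohomology of a line bundle is dual to chiral homology. Xu and Yau \cite{XY} and Xu \cite{Xu} found semiorthogonal collections of symmetric powers of the curve.

\medskip

Rozenblyum's argument has an infinitesimal half, which he carries out in every dimension. It also has a global half, which rests on the affine Grassmannian and on Gaitsgory's contractibility theorem \cite{Ga}, and is confined to curves.

\medskip

Our aim is a global theory in every dimension. To obtain one, we pass from bundles to complexes on $X$, and we regard every exact triangle as a Hecke modification. Two things are then gained. Hecke invariance becomes automatic for sheaves of bounded amplitude. Moreover, the tautological complexes account for \emph{all} sheaves that satisfy a growth condition.

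\ssec{Statement of the main results}

\sssec{}
For a connective commutative DG algebra $R$, let $\CM(R)$ be the space of perfect complexes on $X\times\on{Spec}(R)$, and let $\CK(R)$ be the algebraic K-theory space of this derived scheme. Taking the class of a complex defines a map of prestacks
$$\kappa:\CM\to\CK.$$

Let $\CF$ be a perfect complex on $\CM$, and write $\CF(E)$ for its derived fiber at $E\in\Perf(X)$. We say that $\CF$ has \emph{moderate growth} if there are constants $c_0,c$ such that, for all $a\geq 0$,
$$E\in D^{[-a,a]}(X)\quad\Longrightarrow\quad H^i(\CF(E))=0\ \text{ for } |i|>c_0+ca.$$
We say that $\CF$ is \emph{bounded} if one can take $c=0$. These conditions define full subcategories $\Perf^b(\CM)\subset\Perf^{\on{mod}}(\CM)$. The first contains all vector bundles. The second contains all tensor products of the \emph{tautological complexes}
$$\CE_Q:E\mapsto\Hom(Q,E),\qquad \CE^Q:E\mapsto\Hom(E,Q),\qquad Q\in\Perf(X).$$

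\sssec{}
Our first result describes the bounded complexes.

\begin{thm*}[Corollary \ref{c:bounded}]
The functor $\kappa^*:\Perf^b(\CK)\to\Perf^b(\CM)$ is an equivalence.
\end{thm*}

Thus a vector bundle on $\CM$ does not distinguish an extension from the direct sum, and this holds with all the coherences that define K-theory. No compatibility with direct sums is assumed.

\sssec{}
The main result describes the complexes of moderate growth.

\begin{thm*}[Theorem \ref{t:moderate}]
For $n,m\geq 0$ there are fully faithful functors
$$\Phi^{n,m}:\Perf^b(\CK)\otimes\Perf\bigl([X^n/S_n]\times[X^m/S_m]\bigr)\to\Perf^{\on{mod}}(\CM),$$
whose images form a semiorthogonal decomposition of $\Perf^{\on{mod}}(\CM)$. The blocks are ordered by $n+m$, and distinct blocks with the same value of $n+m$ are orthogonal.
\end{thm*}

The functor $\Phi^{n,m}$ is given by the traceless part of a product of $n$ complexes $\CE_Q$ and $m$ complexes $\CE^Q$. In particular, every complex of moderate growth is obtained from bounded and tautological ones by tensor products, cones and retracts. For a surface, the second tensor factor is the derived category of $\on{Hilb}^n(X)\times\on{Hilb}^m(X)$, by \cite{BKR,Ha}.

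\medskip

Both theorems are deduced from statements about the moduli of objects in an arbitrary smooth and proper DG category (Theorems \ref{t:growth}, \ref{t:descent} and \ref{t:main}).

\ssec{Applications}

\sssec{}
The following result plays the role that Teleman's theorem plays for curves.

\begin{thm*}[Theorem \ref{t:wick}]
Let $\CG\in\Perf^b(\CM)$. Composition of morphisms induces an isomorphism
$$\Gamma(\CM,\CG)\otimes\bigoplus_\sigma\bigotimes_{i=1}^n\Hom(P_i,Q_{\sigma(i)})^\vee\ \simeq\
\Hom\Bigl(\bigotimes_{i=1}^n\CE_{P_i}\otimes\bigotimes_{j=1}^m\CE^{Q_j},\CG\Bigr),$$
where $\sigma$ runs over the bijections $\{1,\dots,n\}\to\{1,\dots,m\}$.
\end{thm*}

\sssec{}
Narasimhan and Ramanan \cite{NR} identified the first order deformations of moduli spaces of stable bundles with fixed determinant with those of the curve. Atiyah and Bott \cite{AB} showed that the cohomology of the stack of bundles is free on tautological classes. We obtain analogues of both theorems for every $X$.

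\begin{cor*}[Corollaries \ref{c:fields} and \ref{c:hodge}]
We have
$$\Gamma(\CM,T(\CM))\simeq\Gamma(\CM,\CO)\otimes\HH^*(X)[1].$$
The Hodge cohomology of $\CM$ is the free graded commutative algebra over $H^*(\CM,\CO)$ on $\bigoplus_{j\geq1}\HH_*(X)^\vee[-2j]$.
\end{cor*}

\sssec{}
When $X$ has a full exceptional collection, we also determine the coefficient category (Theorem \ref{t:exceptional}). On each connected component of $\CM$ one then has $\Gamma(\CO)=k$, the Picard group is $K_0(X)$, and every vector bundle is a direct sum of determinant line bundles. When $X$ is a point, we recover Deligne's categories $\on{Rep}(GL_t)$, $t\in\BZ$.

\ssec{Earlier work, and the limits of the results}

\sssec{}
The closest precedents are topological. Blanc \cite{Bl} showed that the topological realization of $\CM$ is the space of semi-topological K-theory. Gross \cite{Gr} used this to compute the Betti homology of $\CM$, which carries Joyce's vertex algebra structure \cite{Jo}. He found that the cohomology is free on tautological classes for a class of varieties that includes curves and surfaces. These arguments use $\mathbb A^1$-invariance, which fails for quasi-coherent sheaves.

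\medskip

Theorem \ref{t:wick} is a global counterpart of the invariant theory in the Loday--Quillen--Tsygan theorem, which Hennion \cite{He} related to the infinitesimal structure of K-theory. It also resembles Scorichenko's theorem on the stable homology of general linear groups with polynomial coefficients, see \cite{Dj}. Our degree filtration and its derivatives are modeled on Weiss's calculus \cite{We}, and the weight filtration of Appendix \ref{s:linear} on that of Halpern-Leistner \cite{HL}. The plan of proving a global statement about quasi-coherent sheaves by first studying infinitesimal symmetries is taken from \cite{Ro}, although we use none of its theorems.

\sssec{}
Our results concern the whole derived stack $\CM$. They do not describe the open substacks of sheaves or of bundles, which behave differently. For instance, the Verlinde spaces do not survive on $\CM$, see Corollary \ref{c:det}. Also, we compute $\Perf(\CK)$ and $\Gamma(\CM,\CO)$ only in the presence of a full exceptional collection.

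\ssec{Organization of the paper}

In Sect.~\ref{s:degree} we define the degree of a perfect complex on $\CM$, and show that moderate growth implies finite degree. This is where the derived structure of $\CM$ is essential. In Sect.~\ref{s:reciprocity} we present one stack of modifications as a tower of linear stacks in two ways, and obtain a reciprocity formula on which the rest of the paper is based. Sect.~\ref{s:K} identifies the complexes of degree zero with complexes on $\CK$. The main theorem is proved in Sect.~\ref{s:main}, and the applications in Sect.~\ref{s:appl}. Appendix \ref{s:linear} treats perfect complexes on linear stacks.

\ssec{Conventions and notation}

\sssec{}
All constructions are derived. In particular, $\Hom$ and $\Gamma$ denote complexes. Prestacks are functors on connective commutative DG $k$-algebras. A DG category is small, stable, idempotent complete and $k$-linear, and functors between DG categories are exact and $k$-linear. In a semiorthogonal decomposition there are no maps from later blocks to earlier ones, and every object has finitely many non-zero components. We write $\Perf^b$ for the perfect complexes whose fibers at $k$-points lie in a fixed range of degrees.

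\sssec{}
We fix a smooth and proper DG category $\CC$ and a generator $P\in\CC$, and put $A=\End(P)$ and $\CC_R=\CC\otimes\Perf(R)$. Define $\CM=\CM_\CC$ and $\CK=\CK_\CC$ by
$$\CM(R)=(\CC_R)^{\on{grpd}},\qquad\CK(R)=\Omega^\infty K(\CC_R).$$
Let $\CE$ be the universal object over $\CM$. The complexes $\CE_Q=\CHom(Q,\CE)$ and $\CE^Q=\CHom(\CE,Q)$ are perfect. Put
$$\CT^{n,m}=(\CE_P)^{\otimes n}\otimes(\CE^P)^{\otimes m}.$$

By \cite{TV}, $\CM$ is locally geometric and locally of finite presentation, with tangent complex $T(\CM)=\CEnd(\CE)[1]$. Hence a perfect complex on $\CM$ vanishes if its fibers at all $k$-points do.

\section{Complexes of finite degree}\label{s:degree}

In this section we measure a perfect complex by the representations of general linear groups that occur in its fibers.

\ssec{The degree filtration}

\sssec{}
For $\chi\in\BZ^N$ put
$$\|\chi\|=\min_{l\in\BZ}\ \sum_i|\chi_i-l|.$$
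This function is subadditive. It is unchanged by permutations, by $\chi\mapsto-\chi$, and by adding multiples of $\one=(1,\dots,1)$. It does not increase when coordinates are deleted. Taking $l$ to be a median, we see that
\begin{equation}\label{e:median}
\|\chi\|=\max_{|I|=N}\Bigl(\sum_{i\in I}\chi_i-\sum_{i\notin I}\chi_i\Bigr)\qquad\text{for }\chi\in\BZ^{2N}.
\end{equation}

\sssec{}
Let $t_N:\CM\to\CM$ be the translation $E\mapsto E\oplus P^{\oplus N}$. The group $GL_N$ acts on this map by automorphisms. For $\CF\in\Perf(\CM)$, its diagonal torus gives a decomposition
$$t_N^*\CF=\bigoplus_{\chi\in\BZ^N}\CF\wt\chi,$$
which is finite over every affine scheme. We call $\chi$ a \emph{weight} of $\CF$ if $\CF\wt\chi\neq0$. We say that $\CF$ has \emph{degree $\leq d$} if $\|\chi\|\leq d$ for all of its weights and all $N$. The same definition applies to a perfect complex on $\CM\times Z$, for any prestack $Z$.

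\medskip

The complexes of degree $\leq d$ form a thick subcategory $\Perf_{\leq d}(\CM)$, closed under duals and under pullback by translations $E\mapsto E\oplus Q$. Degree is subadditive under tensor products. The complexes $\CE_Q$ and $\CE^Q$ have degree $\leq1$, so $\CT^{n,m}$ has degree $\leq n+m$.

\medskip

We say that a complex of degree $\leq0$ has \emph{level} $l$ if all of its weights are of the form $l\one$.

\begin{lem}\label{l:special}
Let $E,Q\in\CC$. If $\CF\wt\chi(E)\neq0$, then $\CF\wt\chi(E\oplus Q\oplus Q[1])\neq0$.
\end{lem}

\begin{proof}
Consider the family $E\oplus\on{Cone}(x\cdot\on{id}_Q)$, $x\in\mathbb A^1$. Its member is $E$ for $x\neq0$, and $E\oplus Q\oplus Q[1]$ for $x=0$. The support of the pullback of $\CF\wt\chi$ to $\mathbb A^1$ is closed.
\end{proof}

\ssec{Growth and infinitesimal symmetries}

\sssec{}
For $E\in\CC$, let $a(E)$ be the least $a\geq0$ such that $\Hom(P,E)$ lies in degrees $[-a,a]$. For $\CC=\Perf(X)$, this differs by a bounded amount from the number defined using cohomology sheaves. Indeed, $\Hom(P,-)$ has bounded cohomological amplitude, and the structure sheaf of the diagonal lies in the thick subcategory generated by $P^\vee\boxtimes P$.

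\begin{thm}\label{t:growth}
Let $\CF\in\Perf(\CM)$ and $c\geq 0$. Suppose that $H^i(\CF(E))=0$ whenever $|i|>c_0+c\cdot a(E)$. Then $\CF$ has degree $\leq2c$.
\end{thm}

In particular, complexes of moderate growth have finite degree, and bounded complexes have degree $\leq0$.

\sssec{}\label{sss:lie}
We use two facts from deformation theory. First, the fiber at the base point of a quasi-coherent sheaf on a formal moduli problem is a module over the associated DG Lie algebra, naturally in the formal moduli problem \cite[Theorems 2.0.2 and 2.4.1]{Lu}. Second, the deformations of a finite-dimensional graded vector space $V$ are governed by $\End(V)$ with the commutator bracket \cite[Sect.~5.2]{Lu}.

\medskip

Apply this to the pullback of $\CF$ along the map $\CM_{\Perf(k)}\to\CM$, $V\mapsto E\oplus(V\otimes P)$. We find that the whole graded Lie algebra $\End(V)$ acts on $H^*(\CF(E\oplus V\otimes P))$, compatibly with the gradings. By naturality, the diagonal matrices act by the derivative of the torus action.

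\sssec{Proof of Theorem \ref{t:growth}}
Suppose that $\CF\wt\chi(E)\neq0$, where $\chi\in\BZ^N$. For $s>0$ put
$$V=k^N\oplus k^N[-2s],\qquad E_s=E\oplus P^{\oplus N}[1-2s]\oplus(V\otimes P).$$
Then $a(E_s)\leq2s+a_0$, with $a_0$ independent of $s$. By Lemma \ref{l:special} with $Q=P^{\oplus N}[-2s]$, the space $H=H^*(\CF(E_s))$ contains a weight $\psi\in\BZ^{2N}$ of the diagonal torus of $V$ whose first $N$ coordinates form $\chi$.

\medskip

Since $V$ is even, $\End(V)$ is the ordinary Lie algebra $\mathfrak{gl}_{2N}$ with a grading. To a vector of $H$ of cohomological degree $i$ and weight $\phi$, attach the integer $i-2s\sum_{j>N}\phi_j$. The matrix units preserve this integer. So the vectors on which it takes a given value span a finite-dimensional $\mathfrak{gl}_{2N}$-module, and the weights of this module are stable under permutations.

\medskip

It follows that, for some $i_0$, the space $H$ is non-zero in degree $i_0+2s\sum_{j\in I}\psi_j$ for every subset $I$ of size $N$. By \eqref{e:median}, two of these degrees differ by $2s\|\psi\|$. Therefore
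$$2s\|\chi\|\leq2s\|\psi\|\leq2\bigl(c_0+c(2s+a_0)\bigr).$$
Letting $s\to\infty$ gives $\|\chi\|\leq2c$. \qed

\section{Two-sided modifications and reciprocity}\label{s:reciprocity}

In this section we show that, for $\chi$ extremal, the global sections of $\CF\wt\chi$ can be computed by tensoring $\CF$ with a tautological complex. We freely use Proposition \ref{p:linear} on linear stacks.

\ssec{The stack of two-sided modifications}

\sssec{}
Fix $N\geq1$. Let $U_+$ and $U_-$ be two copies of $P^{\oplus N}$, on which the two factors of $\mathbb T=\Gm^N\times\Gm^N$ act. Each factor contains a diagonal copy of $\Gm$. The \emph{bidegree} of a character $\chi\in\BZ^{2N}$ is the pair of its restrictions to these two copies.

\medskip

Let $\CS$ be the prestack classifying pairs of exact triangles
\begin{equation}\label{e:triangles}
U_+\to E\to E_1,\qquad E'\to E_1\to U_-.
\end{equation}
It carries an action of $\mathbb T$ and two invariant maps $q,p:\CS\to\CM$, which remember $E$ and $E'$, respectively. The split triangles define a section $z$ of $p$, and $q\circ z=t_{2N}$, compatibly with $\mathbb T$.

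\medskip

Direct images will always be taken one weight at a time. That is, the weight $\chi$ part of $q_*\CH$ is the direct image of $\CH\otimes\chi^{-1}$ along $\CS/\mathbb T\to\CM$.

\sssec{}
Let $\CR=\bigoplus_\chi\CR_\chi$ be the direct image $q_*\CO$ in this sense. Consider the $\BZ^{2N}$-graded algebras
$$\CA=\Sym\bigl(\CHom(U_+,\CE)^\vee\oplus\CHom(\CE,U_-)^\vee\bigr),\qquad\BS=\Sym\bigl(\Hom(U_+,U_-)^\vee\bigr).$$
Composition of morphisms makes $\CA$ an $\BS$-algebra. The weights of $\CA$ have bidegrees $(n,-m)$ with $n,m\geq0$, and its part of bidegree $(0,0)$ is $\CO$.

\begin{lem}\label{l:R}
We have $\CR\simeq\CA\otimes_\BS k$.
\end{lem}

\begin{proof}
The map $q$ is a tower of two linear stacks. One first chooses $u:U_+\to E$, and then a map from $E_1=\on{Cone}(u)$ to $U_-$. The two stages are scaled by the two diagonal copies of $\Gm$, with weights $-1$ and $1$. Over the first stage there is an exact triangle
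$$\Hom(U_+,U_-)^\vee\otimes\CO\to\CHom(E,U_-)^\vee\to\CHom(E_1,U_-)^\vee,$$
whose first map is dual to composition with $u$. By Proposition \ref{p:linear}(a), the direct image of $\CO$ to the first stage is therefore $\Sym(\CHom(E,U_-)^\vee)\otimes_\BS k$. In each weight this is a finite extension of pullbacks from $\CM$. Now apply Proposition \ref{p:linear}(a) again, together with the projection formula.
\end{proof}

\sssec{Traceless tensors}\label{sss:Delta}
For $0\leq n,m\leq N$ put
$$\chi_{n,m}=\bigl(1^n,0^{N-n};(-1)^m,0^{N-m}\bigr),\qquad\Delta^{n,m}=(\CR_{\chi_{n,m}})^\vee.$$
We have $\CA_{\chi_{n,m}}=(\CT^{n,m})^\vee$. So the map $\CA\to\CR$ gives a map
$$\iota:\Delta^{n,m}\to\CT^{n,m}.$$
The Koszul filtration of $\CA\otimes_\BS k$ has graded pieces $\CA\otimes\Sym^j(\Hom(U_+,U_-)^\vee[1])$. Hence the cone of $\iota$ is a finite extension of shifts of the complexes $\CT^{n-j,m-j}$, $1\leq j\leq\min(n,m)$. In particular, it has degree $<n+m$, and $\Delta^{n,0}=\CT^{n,0}$.

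\ssec{The reciprocity formula}

\begin{prop}\label{p:reciprocity}
Let $\CF\in\Perf(\CM\times Z)$ have degree $\leq d$. Let $\chi$ have bidegree $(n,-m)$, where $n+m\geq d$. Then restriction along $z$ defines an isomorphism
$$\Gamma(\CM\times Z,\CF\otimes\CR_\chi)\simeq\Gamma(\CM\times Z,\CF\wt\chi).$$
If $n+m>d$, both sides vanish.
\end{prop}

\begin{proof}
We suppress $Z$ and put $\CH=q^*\CF$. By the projection formula, the left-hand side is the weight $\chi$ part of $\Gamma(\CS,\CH)$. We compute it using $p$.

Factor $p$ as $\CS\overset{p_1}\to\CS'\overset{p_2}\to\CM$, where $\CS'$ classifies the second triangle in \eqref{e:triangles}. The map $p_1$ is the linear stack of $M=\CHom(E_1,U_+[1])$. The first diagonal $\Gm$ acts trivially on $\CS'$ and with weight $1$ on $M$. The map $p_2$ is the linear stack of $\CHom(U_-,E'[1])$, on which the second $\Gm$ acts with weight $-1$. Let $z_1,z_2$ be the zero sections. By \eqref{e:median}, every bidegree $(a,b)$ that occurs in $z_2^*z_1^*\CH=t_{2N}^*\CF$ satisfies
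\begin{equation}\label{e:ab}
a-b\leq d\leq n+m.
\end{equation}

Let $\CH_a$ be the part of $z_1^*\CH$ of weight $a$ for the first $\Gm$. By Proposition \ref{p:linear}(b), the weight $n$ part of $(p_1)_*\CH$ is perfect and maps to $\CH_n$. The fiber $\CN$ of this map is locally a finite extension of the complexes
$$\CH_a\otimes\Sym^{a-n}(M^\vee),\qquad a>n.$$
The second $\Gm$ acts on $z_2^*M^\vee$ with weights $0$ and $1$. By \eqref{e:ab}, it acts on $z_2^*\CH_a$ with weights $\geq a-n-m$. Hence its weights are $>-m$ on $z_2^*\CN$, and $\geq-m$ on $z_2^*\CH_n$.

Apply Proposition \ref{p:linear}(b) to $p_2$, with the signs of the weights reversed. It shows that $(p_2)_*\CN$ vanishes in weight $-m$, and that $(p_2)_*\CH_n\to z_2^*\CH_n$ is an isomorphism in weight $-m$. So $p_*\CH\to t_{2N}^*\CF$ is an isomorphism in bidegree $(n,-m)$. Taking global sections in weight $\chi$ proves the first assertion. If $n+m>d$, then $\CF\wt\chi=0$ by \eqref{e:ab}.
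\end{proof}

Taking $d=0$ and $\chi=0$ gives the following.

\begin{cor}\label{c:level}
For $\CG\in\Perf_{\leq0}(\CM)$, pullback along $t_{2N}$ defines an isomorphism $\Gamma(\CM,\CG)\simeq\Gamma(\CM,\CG\wt0)$. In particular, $\Gamma(\CM,\CG)=0$ if $\CG$ is a locally finite direct sum of complexes of non-zero levels.
\end{cor}

\section{Descent to K-theory}\label{s:K}

\ssec{Automatic Hecke invariance}

\sssec{}
Let $\Hecke$ be the prestack of exact triangles $E_1\to E\to E_2$. Let $h,s:\Hecke\to\CM$ send a triangle to $E$ and to $E_1\oplus E_2$, respectively.

\begin{prop}\label{p:additive}
The functors $h^*$ and $s^*$ are isomorphic on $\Perf_{\leq0}(\CM)$.
\end{prop}

\begin{proof}
Let $z:\CM\times\CM\to\Hecke$ be given by the split triangles, so that $hz=sz$. Consider the full subcategory of those $\CH\in\Perf(\Hecke)$ for which $z^*\CH$ has degree $\leq0$ in the first variable. It contains the images of both functors, and it is closed under duals and tensor products. It suffices to show that $z^*$ is fully faithful on it, that is, that
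\begin{equation}\label{e:restrict}
\Gamma(\Hecke,\CH)\to\Gamma(\CM\times\CM,z^*\CH)
\end{equation}
is an isomorphism for every such $\CH$.

Put $M=\CHom(E_2,E_1[1])$. The linear stack $\BV(M\otimes\ell)$ over $\CM\times\CM\times B\Gm$ classifies triangles $\ell\otimes E_1\to E\to E_2$. Taking $\ell\otimes E_1$ as a new variable identifies it with $\Hecke\times B\Gm$, and identifies its zero section with $z\times\on{id}$. Apply Proposition \ref{p:linear}(b) to the pullback of $\CH$. The source of \eqref{e:restrict} becomes the global sections of a complex on $\CM\times\CM$ with a decreasing filtration, whose graded pieces are
$$\CH_w\otimes\Sym^w(M^\vee),\qquad w\geq0.$$
Here the $\CH_w$ are direct summands of $z^*\CH$, and \eqref{e:restrict} is the projection to the piece $w=0$. The filtration is finite over every affine scheme, hence complete. So it suffices to show that the pieces with $w>0$ have no global sections.

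Since $\CC$ is smooth, $M$ lies in the thick subcategory generated by $\CE_P\boxtimes\CE^P$. Hence $\Sym^w(M^\vee)$ lies in the thick subcategory generated by
$$(\CT^{w,0})^\vee\boxtimes(\CT^{0,w})^\vee=\CR_{\chi_{w,0}}\boxtimes(\CT^{0,w})^\vee,$$
where we take $N\geq w$. The required vanishing follows from Proposition \ref{p:reciprocity}, with $Z=\CM$, $d=0$ and $\CF=\CH_w\otimes(\CO\boxtimes(\CT^{0,w})^\vee)$.
\end{proof}

\sssec{}
A functor $f:\CC'\to\CC$ between smooth and proper DG categories induces a map $\CM_{\CC'}\to\CM_\CC$. We write $f^*$ for pullback along it.

\begin{cor}\label{c:additive}\hfill
\begin{enumerate}
\item[(a)] The functor $f^*$ preserves complexes of degree $\leq0$.
\item[(b)] Up to isomorphism, the restriction of $f^*$ to $\Perf_{\leq0}(\CM_\CC)$ depends only on the class of $f$ in $K_0(\Fun(\CC',\CC))$.
\item[(c)] Pullback along a translation $E\mapsto E\oplus Q$ is an autoequivalence of $\Perf_{\leq0}(\CM)$. Its inverse is pullback along $E\mapsto E\oplus Q[1]$.
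\end{enumerate}
\end{cor}

\begin{proof}
(a) Let $\CG$ have degree $\leq0$, and let $E,Q\in\CC$. An elementary matrix acts on $E\oplus Q^{\oplus N}$ through an automorphism of a split triangle that is the identity on the outer terms. By Proposition \ref{p:additive}, it acts trivially on $H^*(\CG(E\oplus Q^{\oplus N}))$. Hence so does $SL_N(k)$, and all torus weights of this space are multiples of $\one$. Now take for $Q$ the image of the generator of $\CC'$.

(b) Write $f\sim g$ if $(f\oplus e)^*\simeq(g\oplus e)^*$ on $\Perf_{\leq0}(\CM_\CC)$ for all functors $e$. This relation is compatible with direct sums. Given a triangle $f_1\to f\to f_2$, apply Proposition \ref{p:additive} to $f_1\oplus e\to f\oplus e\to f_2$. This gives $f\sim f_1\oplus f_2$. In particular, $f\oplus f[1]\sim0$. So the equivalence classes form a group, which is a quotient of $K_0$.

(c) Apply Proposition \ref{p:additive} to the triangle $E\oplus Q\to E\to Q[1]$.
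\end{proof}

\sssec{}\label{sss:K-equiv}
Call $f$ a \emph{K-equivalence} if there is a functor $g$ such that $fg$ and $gf$ have the classes of the identity functors in $K_0$. Such functors have the two-out-of-three property. By Corollary \ref{c:additive}, they induce equivalences on $\Perf_{\leq0}$.

\ssec{The descent theorem}

\begin{thm}\label{t:descent}
The functor $\kappa^*:\Perf(\CK)\to\Perf(\CM)$ is fully faithful, with essential image $\Perf_{\leq0}(\CM)$.
\end{thm}

Every element of $K_0(\CC)$ is the class of an object. So Theorems \ref{t:growth} and \ref{t:descent} together give:

\begin{cor}\label{c:bounded}
The functor $\kappa^*:\Perf^b(\CK)\to\Perf^b(\CM)$ is an equivalence.
\end{cor}

\sssec{}
For the proof we need to present $\CK$ as a colimit. Let $\Pi_n\CC$ be the category of sequences $E_0\to\dots\to E_n$. The simplicial category $\Pi_\bullet\CC$ is the path space of Waldhausen's $S_\bullet\CC$, to which it maps by $E_\bullet\mapsto E_\bullet/E_0$. Put
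$$G_\bullet\CC=\Pi_\bullet\CC\underset{S_\bullet\CC}\times\Pi_\bullet\CC.$$
The realization of $(\Pi_\bullet\CC)^{\on{grpd}}$ is contractible. This gives a natural map
$$|(G_\bullet\CC)^{\on{grpd}}|\to\Omega|(S_\bullet\CC)^{\on{grpd}}|=\Omega^\infty K(\CC),$$
which sends a vertex $(E,E')$ to $[E]-[E']$.

\medskip

This map is an isomorphism. That was proved by Gillet and Grayson \cite{GG} for exact categories, and in \cite{GSVW} for pseudo-additive categories with cofibrations and weak equivalences, which include exact categories with weak equivalences. The latter result applies to $\CC$ and to every $\CC_R$: take cofibrant perfect DG modules, with the graded split exact sequences and the quasi-isomorphisms.

\medskip

The categories $\Pi_n\CC$ and $G_n\CC$ are categories of representations in $\CC$ of finite acyclic quivers. For $G_n\CC$ with $n\geq1$, take the sequence $E_\bullet/E_0$ and the two connecting maps from its last term to $E_0[1]$ and $E'_0[1]$. So these categories are smooth and proper, and their formation commutes with $\CC\mapsto\CC_R$. We obtain isomorphisms of prestacks
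\begin{equation}\label{e:colimits}
\CK\simeq|\CM_{G_\bullet\CC}|,\qquad\CM\simeq|\CM_{\CC\times\Pi_\bullet\CC}|.
\end{equation}
Under them, $\kappa$ is induced by the simplicial functor
$$\phi_\bullet:\CC\times\Pi_\bullet\CC\to G_\bullet\CC,\qquad(E,E_\bullet)\mapsto(E\oplus E_\bullet,E_\bullet).$$

\sssec{Proof of Theorem \ref{t:descent}, Step 1}
We claim that each $\phi_n$ is a K-equivalence. Map its source and its target to $\CC^{n+2}$ by taking $(E,E_0)$, respectively $(E_0,E'_0)$, together with the successive quotients $E_i/E_{i-1}$. Each of these two functors has a section, given by direct sums. In each case the identity functor has a finite filtration whose associated graded is the composite with this section. So both are K-equivalences.

\medskip

They intertwine $\phi_n$ with the functor $(E,E_0,\dots)\mapsto(E\oplus E_0,E_0,\dots)$. This is a K-equivalence, with inverse $(E,E_0,\dots)\mapsto(E\oplus E_0[1],E_0,\dots)$. The claim follows.

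\sssec{Proof of Theorem \ref{t:descent}, Step 2}
The pullback of a perfect complex along any map $\CM_{\CC'}\to\CK$ has degree $\leq0$. Indeed, $SL_N(k)$ acts on the cohomology of its fibers through the abelian group $K_1(\CC)$, hence trivially.

\medskip

Since $\Perf$ takes colimits of prestacks to limits, \eqref{e:colimits} and Corollary \ref{c:additive}(a) now give
$$\Perf(\CK)\simeq\on{Tot}\,\Perf_{\leq0}(\CM_{G_\bullet\CC}),\qquad
\Perf_{\leq0}(\CM)\simeq\on{Tot}\,\Perf_{\leq0}(\CM_{\CC\times\Pi_\bullet\CC}).$$
By Step 1 and Sect.~\ref{sss:K-equiv}, the functor $\phi_\bullet^*$ is a termwise equivalence between the two cosimplicial categories. \qed

\section{The main result}\label{s:main}

\ssec{The blocks}

\sssec{}
Put
$$\CC^{n,m}=\Sym^n(\CC^{\on{op}})\otimes\Sym^m(\CC),$$
where $\Sym^n$ denotes the $S_n$-coinvariants of the $n$-th tensor power. This category has a generator $P^{n,m}$ with endomorphism algebra
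$$B^{n,m}=\bigl((A^{\on{op}})^{\otimes n}\rtimes S_n\bigr)\otimes\bigl(A^{\otimes m}\rtimes S_m\bigr).$$
As $k$ has characteristic zero, $\CC^{n,m}$ is smooth and proper. For $\CC=\Perf(X)$, it is the category $\Perf([X^n/S_n]\times[X^m/S_m])$. The algebra $B^{n,m}$ acts on $\CT^{n,m}$.

\sssec{}
Let $n+m=d\geq1$, and fix $N>d$. For $\CG\in\Perf_{\leq0}(\CM)$, Proposition \ref{p:reciprocity} shows that $\CG\otimes\Delta^{n,m}$ lies in the left orthogonal of $\Perf_{\leq d-1}(\CM)$. The cone of $\iota$ has degree $\leq d-1$. So $\Delta^{n,m}$ represents the restriction of $\Hom(-,\CT^{n,m})$ to this left orthogonal.

\medskip

It follows that $\Delta^{n,m}$ does not depend on $N$, and that it carries an action of $B^{n,m}$ for which $\iota$ is equivariant. This defines a functor
$$\Phi^{n,m}:\Perf_{\leq0}(\CM)\otimes\CC^{n,m}\to\Perf_{\leq d}(\CM),\qquad\CG\boxtimes P^{n,m}\mapsto\CG\otimes\Delta^{n,m}.$$
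Let $\Phi^{0,0}$ be the identity. By Theorem \ref{t:descent}, we may view the source of $\Phi^{n,m}$ as $\Perf(\CK)\otimes\CC^{n,m}$.

\begin{thm}\label{t:main}
The functors $\Phi^{n,m}$ are fully faithful. For each $d\geq1$, the images of those with $n+m=d$ are pairwise orthogonal, and there is a semiorthogonal decomposition
$$\Perf_{\leq d}(\CM)=\Bigl\langle\Perf_{\leq d-1}(\CM),\ \bigoplus_{n+m=d}\Perf(\CK)\otimes\CC^{n,m}\Bigr\rangle.$$
\end{thm}

The proof occupies the next two subsections. Throughout, $N>d=n+m\geq1$ and $t=t_{2N}$.

\ssec{Derivatives}

\sssec{}
For $\CF\in\Perf_{\leq d}(\CM)$, define the \emph{derivative}
$$\partial^{n,m}\CF=\bigoplus_{l\in\BZ}\CF\wt{\chi_{n,m}+l\one}.$$
It is a direct summand of $t^*\CF$.

\begin{lem}\label{l:derivative}\hfill
\begin{enumerate}
\item[(a)] The summand $\CF\wt{\chi_{n,m}+l\one}$ has degree $\leq0$ and level $l$.
\item[(b)] The complex $\CF$ has degree $\leq d-1$ if and only if $\partial^{n,m}\CF=0$ for all $(n,m)$ with $n+m=d$.
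\end{enumerate}
\end{lem}

\begin{proof}
(a) If $\psi$ is a weight of this summand, then $(\chi_{n,m}+l\one,\psi)$ is a weight of $\CF$. So it has norm $\leq d$. At least $2N-d>d$ of its coordinates equal $l$, so the minimum defining the norm is attained at $l$. This gives $d+\sum|\psi_i-l|\leq d$, that is, $\psi=l\one$.

(b) One direction follows from $\|\chi_{n,m}\|=d$. Conversely, suppose that $\CF$ has a weight $\psi\in\BZ^{N'}$ with $\|\psi\|=d$. By Lemma \ref{l:special} with $Q=P^{\oplus j}$, we can extend $\psi$ to a weight with $j$ more coordinates, and the norm is still $d$. So we may assume that $N'\geq2N$. Write $\psi=l\one+\phi$ with $\sum|\phi_i|=d$.

Now $\psi$ is a weight of an algebraic representation $H^*(\CF(E\oplus P^{\oplus N'}))$ of $GL_{N'}$. If $\phi_i\geq2$, choose $j$ with $\phi_j=0$. Then $\psi-e_i+e_j$ is also a weight, since it lies on the root string from $\psi$ to its reflection. We treat the entries $\phi_i\leq-2$ in the same way. After finitely many steps and a permutation, we reach a weight $(\chi_{n,m}+l\one,l\one)$ with $n+m=d$. Hence $\partial^{n,m}\CF\neq0$.
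\end{proof}

\sssec{}\label{sss:tau}
Let us compute the derivatives of the tautological complexes. Each factor $\CE_P$ has weights $0$ and $e_i$, and each factor $\CE^P$ has weights $0$ and $-e_i$. Let $n'+m'=d$. The absolute values of the coordinates of a weight of $\CT^{n',m'}$ add up to at most $d$. It follows that $\CT^{n',m'}\wt{\chi_{n,m}+l\one}=0$ unless $l=0$ and $(n',m')=(n,m)$.

\medskip

In the remaining case, the factors must be matched bijectively with the non-zero coordinates of $\chi_{n,m}$. Therefore
$$\CT^{n,m}\wt{\chi_{n,m}}\simeq\CO\otimes B^{n,m}$$
is a free module of rank one. Its generator $\tau$ is the tensor product of the first $n$ inclusions $P\to U_+$ and the first $m$ projections $U_-\to P$.

\medskip

The map $\iota$ corresponds to the section of $q^*\CT^{n,m}$ formed from the components of $U_+\to E$ and $E\to U_-$. So the isomorphism of Proposition \ref{p:reciprocity} sends $\iota$ to $\tau$.

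\ssec{Proof of Theorem \ref{t:main}}

\sssec{Step 1: full faithfulness and orthogonality}
Let $\CG,\CG'\in\Perf_{\leq0}(\CM)$ and $\CH=\CG^\vee\otimes\CG'$. Let $n'+m'=d$. By Proposition \ref{p:reciprocity} and Sect.~\ref{sss:tau},
\begin{align*}
\Hom(\CG\otimes\Delta^{n,m},\CG'\otimes\Delta^{n',m'})&\simeq\Hom(\Delta^{n,m},\CH\otimes\CT^{n',m'})\\
&\simeq\Gamma\bigl(\CM,\CH\wt0\otimes\CT^{n',m'}\wt{\chi_{n,m}}\bigr).
\end{align*}
This vanishes if $(n',m')\neq(n,m)$. Otherwise it equals $\Gamma(\CM,\CH\wt0)\otimes B^{n,m}\tau$, and the map induced by $\Phi^{n,m}$ is
$$\Gamma(\CM,\CH)\otimes B^{n,m}\to\Gamma(\CM,\CH\wt0)\otimes B^{n,m}\tau,\qquad\eta\otimes b\mapsto t^*\eta\otimes b\tau.$$
It is an isomorphism by Corollary \ref{c:level}. The objects $\CG\boxtimes P^{n,m}$ generate the source of $\Phi^{n,m}$, so the first two assertions of the theorem follow.

\sssec{Step 2: the right adjoints}\label{sss:adjoint}
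Let $\CF\in\Perf_{\leq d}(\CM)$. For $\CG\in\Perf_{\leq0}(\CM)$, Proposition \ref{p:reciprocity} gives
$$\Hom(\CG\otimes\Delta^{n,m},\CF)\simeq\Gamma\Bigl(\CM,\bigoplus_l\CG\wt{l\one}^\vee\otimes\CF\wt{\chi_{n,m}+l\one}\Bigr).$$
We have $t^*\CG=\bigoplus_l\CG\wt{l\one}$, and the $l$-th summand has level $l$. By Lemma \ref{l:derivative}(a), the complex on the right is the level zero summand of $(t^*\CG)^\vee\otimes\partial^{n,m}\CF$. The complementary summand has no global sections, by Corollary \ref{c:level}. Thus
\begin{equation}\label{e:adjoint}
\Hom(\CG\otimes\Delta^{n,m},\CF)\simeq\Hom(t^*\CG,\partial^{n,m}\CF),
\end{equation}
naturally in $\CG$. By Corollary \ref{c:additive}(c), this functor of $\CG$ is represented by a translate of $\partial^{n,m}\CF$.

\medskip

Since $P^{n,m}$ is a generator, the functor $\CG\mapsto\Hom(\Phi^{n,m}(\CG\boxtimes Q),\CF)$ is then representable for every $Q\in\CC^{n,m}$. The representing objects form a functor $(\CC^{n,m})^{\on{op}}\to\Perf_{\leq0}(\CM)$. As $\CC^{n,m}$ is smooth and proper, we have
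\begin{equation}\label{e:dualizable}
\CD\otimes\CC^{n,m}\simeq\Fun\bigl((\CC^{n,m})^{\on{op}},\CD\bigr)
\end{equation}
for every DG category $\CD$. The resulting object of $\Perf_{\leq0}(\CM)\otimes\CC^{n,m}$ represents $\Hom(\Phi^{n,m}(-),\CF)$. So $\Phi^{n,m}$ has a right adjoint.

\sssec{Step 3: generation}
By Steps 1 and 2, the direct sum of the functors $\Phi^{n,m}$ with $n+m=d$ is fully faithful and has a right adjoint. By \eqref{e:adjoint}, the right orthogonal of its image in $\Perf_{\leq d}(\CM)$ consists of the complexes all of whose derivatives vanish. By Lemma \ref{l:derivative}(b), this is $\Perf_{\leq d-1}(\CM)$. \qed

\ssec{Complexes of moderate growth}

\begin{thm}\label{t:moderate}
Let $\CC=\Perf(X)$, with $X$ smooth and projective. The functors $\Phi^{n,m}$ restrict to a semiorthogonal decomposition
$$\Perf^{\on{mod}}(\CM)=\bigl\langle\Perf^b(\CK)\otimes\Perf([X^n/S_n]\times[X^m/S_m])\bigr\rangle_{n,m\geq0},$$
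ordered by $n+m$.
\end{thm}

\begin{proof}
We first show that a complex $\CG$ of degree $\leq0$ and of moderate growth is bounded. By Corollary \ref{c:additive}(b) with $\CC'=\Perf(k)$, the fiber $\CG(E)$ depends only on the class of $E$ in $K_0(X)$. Every class is represented by $F_0\oplus F_1[1]$, with $F_0$ and $F_1$ coherent sheaves. The growth condition for $a=1$ therefore bounds all fibers.

The blocks in the statement consist of complexes of moderate growth. They are embedded fully faithfully and semiorthogonally, by Theorem \ref{t:main}. Now let $\CF$ have moderate growth. By Theorem \ref{t:growth}, it has degree $\leq d$ for some $d$. We show by induction on $d$ that it is generated by the blocks.

For $d=0$, apply the first paragraph and Corollary \ref{c:bounded}. For $d\geq1$, the derivatives of $\CF$ have degree $\leq0$ and moderate growth, so they are bounded. Hence the representing objects of Sect.~\ref{sss:adjoint} lie in $\Perf^b(\CM)$. By \eqref{e:dualizable}, the components of $\CF$ with $n+m=d$ lie in $\Perf^b(\CK)\otimes\CC^{n,m}$. The remaining component then has moderate growth and degree $\leq d-1$.
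\end{proof}

\begin{rem}
The structure sheaf of an open and closed substack of $\CM$ has degree $\leq0$. Tensoring with it, we see that the results of this section and the next also hold on each connected component separately.
\end{rem}

\section{Applications and examples}\label{s:appl}

\ssec{Cohomology of tautological complexes}

\sssec{}
Let $P_1,\dots,P_n,Q_1,\dots,Q_m\in\CC$. Composition gives maps $\CE_{P_i}\otimes\CE^{Q_j}\to\Hom(P_i,Q_j)\otimes\CO$. Multiplying them according to a bijection $\sigma:\{1,\dots,n\}\to\{1,\dots,m\}$, we obtain for every $\CG$ a map
\begin{equation}\label{e:wick}
\Gamma(\CM,\CG)\otimes\bigoplus_\sigma\bigotimes_i\Hom(P_i,Q_{\sigma(i)})^\vee\to
\Hom\Bigl(\bigotimes_i\CE_{P_i}\otimes\bigotimes_j\CE^{Q_j},\CG\Bigr).
\end{equation}

\begin{thm}\label{t:wick}
If $\CG$ has degree $\leq0$, then \eqref{e:wick} is an isomorphism. In particular, its target vanishes for $n\neq m$.
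\end{thm}

\begin{proof}
The map is natural and exact in each $P_i$ and $Q_j$. So we may assume that all of them equal $P$. Take $N\geq n,m$, and consider the graded $\BS$-module $\CN=\bigoplus_\chi\Gamma(\CM,\CG\otimes\CA_\chi)$. The Koszul filtration is finite in each weight. So Lemma \ref{l:R} and Proposition \ref{p:reciprocity} give
$$\CN\otimes_\BS k\simeq\bigoplus_\chi\Gamma(\CM,\CG\otimes\CR_\chi)\simeq\Gamma(\CM,\CG),$$
concentrated in weight $0$. Thus $\Gamma(\CM,\CG)\otimes\BS\to\CN$ becomes an isomorphism after applying $-\otimes_\BS k$.

Grade by the difference of the two components of the bidegree. Both modules are then non-negatively graded, and the generators of $\BS$ have positive degree. By the graded Nakayama lemma, the map is an isomorphism. Its part of weight $\chi_{n,m}$ is \eqref{e:wick}.
\end{proof}

By Serre duality, the dual of $\CE_Q$ has the form $\CE^{Q'}$, and conversely. So the theorem applies to every tensor product of tautological complexes and their duals.

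\begin{cor}\label{c:det}
Suppose that $\Hom(Q,Q')$ has non-zero Euler characteristic for some $Q'\in\CC$. Then $\Gamma(\CM,\det(\CE_Q)\otimes\CT)=0$ for every tensor product $\CT$ of tautological complexes.
\end{cor}

\begin{proof}
The line bundle $\det(\CE_Q)$ has degree $\leq0$, and its level is the Euler characteristic of $\Hom(Q,P)$. Replacing $P$ by $P\oplus Q'$ if necessary, we may assume that this level is non-zero. Apply Corollary \ref{c:level} and Theorem \ref{t:wick}.
\end{proof}

\ssec{Vector fields and differential forms}

\begin{cor}\label{c:fields}
We have $\Gamma(\CM,T(\CM))\simeq\Gamma(\CM,\CO)\otimes\HH^*(\CC)[1]$.
\end{cor}

\begin{proof}
Since $\Phi^{1,0}$ is fully faithful, $\Hom(\CE_P,\CE_P)\simeq\Gamma(\CM,\CO)\otimes A$ as an $A$-bimodule. Since $P$ is a generator, $\CEnd(\CE)$ is the Hochschild cochain complex of $A$ with coefficients in $\CHom(\CE_P,\CE_P)$. Finally, $A$ is smooth, so Hochschild cochains commute with tensoring by $\Gamma(\CM,\CO)$.
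\end{proof}

\sssec{}
Taking the trace of a product defines maps $\CEnd(\CE)^{\otimes j}\to\HH_*(\CC)\otimes\CO$. Since $T^*(\CM)[-1]=\CEnd(\CE)^\vee[-2]$, their duals give maps
$$\HH_*(\CC)^\vee[-2j]\to\Gamma\bigl(\CM,\Sym^j(T^*(\CM)[-1])\bigr),\qquad j\geq1.$$
These are the counterparts in Hodge cohomology of the Atiyah--Bott classes.

\begin{cor}\label{c:hodge}
These maps induce an isomorphism
$$\Gamma(\CM,\CO)\otimes\Sym\Bigl(\bigoplus_{j\geq1}\HH_*(\CC)^\vee[-2j]\Bigr)\simeq\bigoplus_{r\geq0}\Gamma\bigl(\CM,\Sym^r(T^*(\CM)[-1])\bigr).$$
\end{cor}

\begin{proof}
We have $\CEnd(\CE)\simeq\CE_P\otimes_A\CE^P$. Let $H_j$ be the cyclic tensor product over $A$ of $j$ copies of the bimodule $A$. Theorem \ref{t:wick}, its naturality and the smoothness of $A$ give
$$\Gamma\bigl(\CM,(\CEnd(\CE)^\vee)^{\otimes r}\bigr)\simeq\Gamma(\CM,\CO)\otimes\bigoplus_{\sigma\in S_r}\ \bigotimes_{\gamma\text{ a cycle of }\sigma}H_{|\gamma|}^\vee.$$
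The group $S_r$ acts on the index set by conjugation. Multiplication identifies $H_j$ with $\HH_*(\CC)$. By edgewise subdivision, the rotation action of $\BZ/j$ on $H_j$ is the restriction of the circle action, so it is trivial on cohomology. Hence, on taking $S_r$-invariants, the conjugacy class with $r_j$ cycles of length $j$ contributes $\bigotimes_j\Sym^{r_j}(\HH_*(\CC)^\vee)$. Now shift by $-2r$ and sum over $r$.
\end{proof}

\ssec{Categories with a full exceptional collection}

\sssec{}
Suppose that $\CC$ has a full exceptional collection $Q_1,\dots,Q_r$. The ranks and determinants of the complexes $\CHom(Q_i,-)$ define a map
$$\delta:\CK\to(\BZ\times B\Gm)^r.$$

\begin{thm}\label{t:exceptional}
The functor $\delta^*$ is an equivalence on perfect complexes. Consequently, the connected components $\CM_\alpha$ of $\CM$ are indexed by $\alpha\in K_0(\CC)$, and:
\begin{enumerate}
\item[(a)] $\Gamma(\CM_\alpha,\CO)=k$, and $Q\mapsto\det(\CE_Q)$ identifies $K_0(\CC)$ with $\on{Pic}(\CM_\alpha)$.
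\item[(b)] Every bounded perfect complex on $\CM_\alpha$ is a finite direct sum of shifts of line bundles.
\item[(c)] The category of complexes of finite degree on $\CM_\alpha$ is the orthogonal direct sum, over $[Q]\in K_0(\CC)$, of the categories $\det(\CE_Q)\otimes\langle\CC^{n,m}\rangle_{n,m\geq0}$.
\end{enumerate}
\end{thm}

\begin{proof}
By additivity of K-theory, the functors $\CHom(Q_i,-)$ identify $\CK$ with $(\CK_{\Perf(k)})^r$. Consider the natural map
$$i:(\BZ\times BGL_\infty)^r\to\CK.$$
For every connective $R\neq0$, the map $i(R)$ is an acyclic map onto a union of connected components, namely the plus construction \cite[Sect.~VI.7]{EKMM}. Also, $i$ is surjective locally in the Zariski topology. The cohomology of a prestack over an affine scheme, with coefficients pulled back from that scheme, depends only on its presheaf of $k$-linear chains. Applying this to the fibers of $i$, we see that $i^*$ is fully faithful.

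A perfect complex on $(BGL_\infty)^r$ is a finite-dimensional graded vector space with compatible actions of the groups $(GL_N)^r$. For $N$ large, $(SL_N)^r$ acts trivially on it. So $i^*\circ\delta^*$ is an equivalence. Therefore $i^*$ and $\delta^*$ are both equivalences.

Now (a) and (b) follow from Corollary \ref{c:bounded}. Part (c) follows from Theorem \ref{t:main}; the orthogonality for different $[Q]$ follows from Theorem \ref{t:wick}, since a non-trivial character of $\Gm^r$ has no cohomology.
\end{proof}

\sssec{The stack of perfect complexes}
Let $\CC=\Perf(k)$, and let $\CM_t$ be the stack of perfect complexes of rank $t$. By Theorems \ref{t:wick} and \ref{t:exceptional}, the complex of maps between two products of copies of $\CE$ and $\CE^\vee$ lies in degree zero, with a basis given by the walled Brauer diagrams. These products therefore generate the bounded homotopy category of Deligne's category $\on{Rep}(GL_t)$ \cite{De}. We conclude that
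$$\Perf^{\on{mod}}(\CM_t)\simeq\bigoplus_{l\in\BZ}\ \det(\CE)^{\otimes l}\otimes K^b(\on{Rep}(GL_t)).$$

\appendix

\section{Perfect complexes on linear stacks}\label{s:linear}

The linear stacks in this paper are attached to perfect complexes of arbitrary amplitude, so they are both derived and higher stacks. Here we check that the usual weight arguments apply to them. Part (a) below is known, see \cite{Mo}. Part (b) is a version of the weight filtration in \cite{HL}.

\ssec{The weight filtration}

\sssec{}
Let $Z$ be a prestack and $M\in\Perf(Z)$. The \emph{linear stack} $\BV(M)\to Z$ has fiber $\Omega^\infty(y^*M)$ over a point $y\in Z(R)$. Let $\ell$ be the line bundle of weight $1$ on $B\Gm$. The linear stack $\BV(M\otimes\ell)$ over $Z\times B\Gm$ is the quotient of $\BV(M)$ by scaling. Let $z$ be its zero section and $\pi$ its projection to $Z$.

\medskip

For a perfect complex $\CH$ on $\BV(M\otimes\ell)$, write
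$$z^*\CH=\bigoplus_w\CH_w\otimes\ell^w,\qquad\Gamma_a(\CH)=\pi_*(\CH\otimes\ell^{-a}).$$
Thus $\Gamma_a(\CH)$ is the weight $a$ part of the direct image.

\begin{prop}\label{p:linear}\hfill
\begin{enumerate}
\item[(a)] We have $\Gamma_{-j}(\CO)\simeq\Sym^j(M^\vee)$ for $j\geq0$, and $\Gamma_{-j}(\CO)=0$ for $j<0$.
\item[(b)] The complex $\Gamma_a(\CH)$ is perfect, and its formation commutes with base change in $Z$. It has a canonical decreasing filtration, finite over every affine scheme mapping to $Z$, with graded pieces
$$\CH_w\otimes\Sym^{w-a}(M^\vee),\qquad w\geq a.$$
The projection to the piece $w=a$ is given by restriction along $z$.
\end{enumerate}
\end{prop}

\ssec{Proof of Proposition \ref{p:linear}}

\sssec{Step 1}
Let $Z=\on{Spec}(R)$. We first prove (a) together with two further statements:
\begin{enumerate}
\item[(i)] If $\CH_w=0$ for all $w>a$, then $\Gamma_a(\CH)\to\CH_a$ is an isomorphism.
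\item[(ii)] If $z^*\CH=0$, then $\CH=0$.
\end{enumerate}

Suppose that $M$ has Tor-amplitude in cohomological degrees $\geq0$. Then $M^\vee$ is connective, and $\BV(M)$ is the spectrum of $S=\Sym(M^\vee)$. This gives (a). The algebra $S$ lies in weights $\leq0$, with $R$ in weight $0$, and $\CH$ is a perfect graded $S$-module. So the weights of $\CH$ are bounded above, and its highest non-zero weight component is also that of $z^*\CH=\CH\otimes_SR$. This gives (i) and (ii).

\sssec{Step 2}
Suppose that $M$ has Tor-amplitude in degrees $\geq-r$, with $r\geq1$. We argue by induction on $r$. A cell structure on $M$ gives a triangle $M_0\to M\to M'$, where $M_0$ has Tor-amplitude $\geq0$ and $M'$ has Tor-amplitude in $[-r,-1]$.

\medskip

Let $M_\bullet$ be the \v Cech nerve of $M_0\to M$. The term $M_n$ is an extension of $M_0$ by $(M'[-1])^{\oplus n}$, so it has Tor-amplitude $\geq-r+1$. The map $\BV(M_0)\to\BV(M)$ is surjective on $\pi_0$ of points over every connective algebra. Hence
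$$\BV(M\otimes\ell)\simeq|\BV(M_\bullet\otimes\ell)|,$$
compatibly with the zero sections.

\medskip

So $\Gamma_a(\CH)$ is the totalization of the corresponding complexes for the $M_n$, and (i) and (ii) follow from the induction hypothesis. So does (a). Indeed, $M\simeq|M_\bullet|$, the functor $\Sym^j$ preserves geometric realizations, and $\Sym^j(M)^\vee\simeq\Sym^j(M^\vee)$ in characteristic zero.

\sssec{Step 3}
Let $w$ be the highest weight of $z^*\CH$. By (i) and adjunction, there is a map $\pi^*\CH_w\otimes\ell^w\to\CH$ that restricts along $z$ to the inclusion of the weight $w$ summand. Pass to its cone and repeat. By (ii), we obtain a finite decreasing filtration of $\CH$ with graded pieces $\pi^*\CH_w\otimes\ell^w$.

\medskip

By (a), there are no maps from $\pi^*(-)\otimes\ell^w$ to $\pi^*(-)\otimes\ell^{w'}$ for $w>w'$. So the filtration is that of a semiorthogonal decomposition. In particular, it is canonical and compatible with base change in $R$. Applying $\Gamma_a$, and using (a) and the projection formula, we obtain (b) over affine bases. These constructions commute with base change, so they glue over an arbitrary prestack $Z$. \qed

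\end{document}
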